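# Optimal estimation of structural nested mean models with many treatment times

Claude

*Autonomous unpublished manuscript*

## Abstract

Structural nested mean models are expected to be more precise than marginal structural models when treatment is decided many times, because they do not require long products of inverse probability weights. We determine how the minimax sample size grows with the number $K$ of treatment times. For marginal structural models it is exponential in $K$. The ordinary g-estimator of a structural nested mean model can also have exponential variance, but this is avoidable.

For coarse structural nested mean models, the sample size is polynomial in $K$ with baseline effect modifiers. With time-varying effect modifiers it is $\exp\sqrt{2K\log(1/\varepsilon)\log\Gamma}$, up to polynomial factors, where $\varepsilon$ is the positivity constant and $\Gamma$ measures the conditioning of the effect modifiers. For repeated treatments, its logarithm is of order $\sqrt K$ with baseline effect modifiers and $\sqrt{K\log K}$ with time-varying ones. We find both leading constants. With time-varying effect modifiers, the optimal rates are attained by a closed-form estimator that weights over a short window and blips off the treatments after that window. The same method gives the minimax sample size for off-policy evaluation with linear value functions from complete trajectories with bounded one-step weights.

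**Keywords:** Causal inference; Curse of horizon; G-estimation; Marginal structural models; Minimax rates; Structural nested models

## 1 Introduction

In many longitudinal studies, treatment is decided at dozens or hundreds of times. Each decision may depend on covariates that were affected by earlier treatment. An analysis has to adjust for this confounding at every time, and the adjustments accumulate.

Two classes of models are commonly used. Marginal structural models (MSMs; Robins, Hernán and Brumback 2000) describe mean outcomes under fixed treatment sequences. They are fitted with products of inverse probability weights, whose variance can grow exponentially with the number $K$ of treatment times. Liu et al. (2018) call this the curse of horizon. Structural nested mean models (SNMMs; Robins 1994) describe the effect of one treatment decision given the past. They are fitted by g-estimation, which removes the effects of later treatments from the outcome and uses no such products. Coarse SNMMs (Robins 1998, Lok and DeGruttola 2012) are the version for a treatment that is initiated once.

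Robins (2000) and Vansteelandt and Joffe (2014) discuss the advantages of SNMMs. Lok (2021) derives optimal estimating equations for coarse SNMMs with $K$ fixed, and asks whether they are more precise than MSMs when interest lies in effect modification by baseline covariates. Efficiency theory for fixed $K$ does not say how large the optimal variance is.

G-estimation has its own source of instability: errors in the estimated effects of late treatments are passed on to the earlier ones. Lewis and Syrgkanis (2021) give a finite-sample bound for recursive g-estimation. It is polynomial in $K$ when treatments depend weakly on earlier treatments, and exponential otherwise. For the related problem of evaluating a policy with a linear value function, Wang, Foster and Kakade (2021) prove that exponential error amplification can be unavoidable. We know of no earlier sub-exponential upper bound for general linear SNMMs, and of no minimax lower bound in $K$ for them.

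This article gives matching upper and lower bounds (Theorem 6.1). SNMMs reduce the exponent from $K$ to essentially $\sqrt K$. No estimator can do better, even in a trial where every treatment is assigned by a fair coin. The exception is the setting of Lok's question, where the sample size is polynomial in $K$ for coarse SNMMs and exponential for MSMs.

Our main estimator combines weighting and g-estimation. Weighting for a few steps and then using a model is familiar from reinforcement learning (Precup, Sutton and Singh 2000, Thomas and Brunskill 2016), and Qian et al. (2021) use weights of the same form for short-term effects. What is new here is that suitable window lengths remove the exponential growth, and that the resulting rate is optimal. All proofs are in the Appendix.

## 2 Setting and notation

We observe $n$ independent copies of $(L_1,A_1,\ldots,L_K,A_K,Y)$, with covariates $L_m$, binary treatments $A_m$, and an outcome $Y$. Overbars denote histories. The history before decision $m$ is $X_m=(\overline L_m,\overline A_{m-1})$, and the propensity score is $p_m=pr(A_m=1\mid X_m)$. We consider two kinds of treatment.

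* **Initiation.** Treatment starts at a time $T$, with $T=K+1$ if it never starts. We code $A_m=1_{\{T=m\}}$, so $p_m=0$ after initiation.
* **Repeated treatment.** Every sequence in $\{0,1\}^K$ is possible.

$Y^{(\overline a)}$ is the counterfactual outcome under the sequence $\overline a$, and $Y^{(\emptyset)}$ is the outcome without treatment. All outcomes lie in $[-1,1]$.

The covariates $L_m$ include effect modifiers $Z_m\in\mathbb R^d$ with Euclidean norm $|Z_m|\le1$. We speak of *baseline* modifiers if $Z_m=Z$ for all $m$, and of *time-varying* modifiers in the general case. For $\psi=(\psi_1,\ldots,\psi_K)$ with $\psi_m\in\mathbb R^d$, let $\|\psi\|=\sum_m|\psi_m|$. $P_n$ is the empirical measure.

## 3 Structural nested mean models and marginal structural models

**Definition 3.1** *(SNMM).* For every $m$, on $p_m>0$,
$$E\bigl[Y^{(\overline A_{m-1},1,0,\ldots,0)}-Y^{(\overline A_{m-1},0,0,\ldots,0)}\mid X_m\bigr]=\psi_{*m}^\top Z_m .$$

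For initiation, this is a linear coarse SNMM: it compares starting at time $m$ with never starting. With outcomes measured over time, it can be applied to each outcome separately.

**Definition 3.2** *(MSM).* For every possible sequence $\overline a$,
$$E\bigl[Y^{(\overline a)}-Y^{(\emptyset)}\mid Z\bigr]=\sum_m a_m\psi_{*m}^\top Z .$$

Under the assumptions below, an SNMM with baseline modifiers implies the MSM with the same $\psi_*$. It assumes in addition that time-varying covariates do not modify the treatment effect.

## 4 No unmeasured confounding, consistency and positivity

**Assumption 4.1** *(No unmeasured confounding and consistency).* Given $X_m$, $A_m$ is independent of the counterfactual covariates and outcomes. The observed variables equal their counterfactuals under the treatment received.

**Assumption 4.2** *(Positivity).* For repeated treatment, $\varepsilon\le p_m\le1-\varepsilon$. For initiation, $K^{-2}\le p_m\le1-\varepsilon$ on $T\ge m$. Here $0<\varepsilon\le1/2$ is fixed, and we write $\lambda=\log(1/\varepsilon)$.

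**Assumption 4.3** *(Information at each time).* For a fixed $\Gamma>1$ and every $m$,
$$v_m:=E[p_m(1-p_m)]\ge K^{-2},\qquad \Sigma_m:=E[p_m(1-p_m)Z_mZ_m^\top]\succeq \frac{v_m}{\Gamma}I .$$
In models with baseline modifiers, also $E[p_m(1-p_m)\mid Z]\ge K^{-2}$.

Assumption 4.3 makes each $\psi_{*m}$ easy to estimate if the later effects are known. It implies $d\le\Gamma$. Since treatment effects are at most 2 in absolute value, it also implies $|\psi_{*m}|\le2\sqrt\Gamma$.

We make Assumptions 4.1–4.3 through Section 6. We impose no smoothness, Markov property or outcome regression model.

## 5 Estimation: unbiased estimating equations

Let
$$D_m(\psi)=\sum_{j\ge m}A_j\psi_j^\top Z_j,\qquad H_m(\psi)=Y-D_m(\psi),$$
and write $D=D_1$ and $H=H_1$. The next lemma restates the basic property of SNMMs (Robins 1994): the mean of the blipped-down outcome does not depend on how treatment is assigned.

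**Lemma 5.1** *(REWEIGHTING).* Suppose the SNMM holds. Let $w_j=w_j(X_j,A_j)$ be bounded, with $E[w_j\mid X_j]=1$. Then
$$E[w_{m+1}\cdots w_K H_m(\psi_*)\mid X_m,A_m]=E[H_m(\psi_*)\mid X_m].$$
In particular, $E[w_1\cdots w_KH(\psi_*)\mid X_1]=E[H(\psi_*)\mid X_1]$.

For a number $C>1$, define scales and window lengths by
$$s_m=\exp\sqrt{\lambda(K-m)\log C},\qquad \ell_m=\#\{j: m<j\le K,\ s_j\ge s_m/C\}.\tag{1}$$
The window after time $m$ is $\{m+1,\ldots,m+\ell_m\}$. Its length is about $2\sqrt{(K-m)\log C/\lambda}$.

**Definition 5.2** *(WINDOWED G-ESTIMATOR).* Take $C=\sqrt\Gamma$ for initiation and $C=6\sqrt{\Gamma K}$ for repeated treatment. Let
$$W_m=\prod_{j=m+1}^{m+\ell_m}\frac{1-A_j}{1-p_j}.$$
The windowed g-estimator solves
$$P_n\bigl\{Z_m(A_m-p_m)W_mH_m(\psi)\bigr\}=0,\qquad m=1,\ldots,K.\tag{2}$$

These equations are unbiased by Lemma 5.1. They are linear and triangular, so they can be solved backwards from $m=K$. Replacing $W_m$ by 1 gives the *ordinary g-estimator*.

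Because $W_mA_j=0$ within the window, equation $m$ does not involve $\psi_{m+1},\ldots,\psi_{m+\ell_m}$. Informally, windows of length $\ell$ multiply the variance by $e^{\lambda\ell}$, but an error is then passed on only $K/\ell$ times. The two costs balance when $\ell$ is near $\sqrt K$.

## 6 Optimal dependence on the number of treatment times

### 6.1 The minimax sample size

For a given model, let $N(\eta)$ be the smallest $n$ with the following property. For every $d$ and every choice of known propensity functions, some estimator satisfies $pr(\|\hat\psi-\psi_*\|\le\eta)\ge3/4$ under all laws in the model with those propensities.

Define
$$g(u)=-\log\{\varepsilon e^u+(1-\varepsilon)e^{-u}\},\qquad u_0=\log\frac{1-\varepsilon}{\varepsilon},\qquad J=\int_0^{u_0}\frac{g(u)}u\,du .$$
For $\varepsilon<1/2$, $g$ is positive on $(0,u_0)$ and negative beyond $u_0$, so $0<J<\infty$.

**Theorem 6.1** *(MINIMAX SAMPLE SIZE).* Fix $\varepsilon<1/2$ and $\Gamma>1$. As $K\to\infty$, uniformly in $0<\eta\le1/6$, the quantity $\log\{\eta^2N(\eta)\}$ is as follows.

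| Model | Initiation | Repeated treatment |
|---|---|---|
| SNMM, baseline modifiers | $O(\log K)$ | $2\sqrt{JK}+o(\sqrt K)$ |
| SNMM, time-varying modifiers | $\sqrt{2\lambda K\log\Gamma}+O(\log K)$ | $\sqrt{2\lambda K\log K}+O(\sqrt K)$ |
| MSM | $\lambda K+O(\log K)$ | $\Theta(K)$ |

The middle row also holds for $\varepsilon=1/2$. All lower bounds hold within one-parameter submodels in which $d=1$ and the law of $(\overline L_K,\overline A_K)$ is known.

The last row is the familiar curse of horizon, and is included for comparison. The first and last entries for initiation answer the question of Lok (2021) in the minimax sense: the assumptions of the coarse SNMM reduce an exponential sample size to a polynomial one.

The lower bounds need little structure. The bound $2\sqrt{JK}$ holds without any covariates. The bound $\sqrt{2\lambda K\log K}$ holds with independently randomized treatments and one binary effect modifier. The submodels are smooth, so the Cramér–Rao inequality gives the same lower bounds for the logarithm of the worst-case asymptotic variance of regular estimators.

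### 6.2 The windowed g-estimator attains the optimal rate

In observational studies the propensity scores are estimated. Let $\hat p_m(X_m)\in[0,1-\varepsilon]$ be fixed working propensities, for example fitted on an independent sample, that vanish after initiation. Let
$$\rho=\sum_mE\,\mathrm{kl}(p_m,\hat p_m),$$
where $\mathrm{kl}$ is the Kullback–Leibler divergence between Bernoulli laws.

**Theorem 6.2** *(OPTIMAL ESTIMATOR).* Suppose the SNMM holds. Use $\hat p_m$ in place of $p_m$ throughout (2). For $0<\alpha<1$, suppose that
$$\eta_n:=32\,\alpha^{-1}\Gamma^{3/2}K^6s_1\bigl(n^{-1/2}+\rho^{1/2}\bigr)\le1 .$$
Then, with probability at least $1-\alpha$, (2) has a unique solution $\hat\psi$, and $\|\hat\psi-\psi_*\|\le\eta_n$.

Taking $\rho=0$ gives the upper bounds in the middle row of Theorem 6.1. A treatment model fitted with $\rho\le K^{O(1)}/n$ changes only the polynomial factor.

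Since $(1-A_j)/(1-p_j)=1-(A_j-p_j)/(1-p_j)$, the factor $Z_m(A_m-p_m)W_m$ telescopes into a sum $\sum_jq_j(X_j)(A_j-p_j)$. For initiation, (2) therefore belongs to the class of estimating equations studied by Lok (2021). Whenever her estimator is optimal in that class, its asymptotic variance is at most that of the windowed g-estimator.

### 6.3 For comparison, the ordinary g-estimator

**Theorem 6.3** *(ORDINARY G-ESTIMATION IS NOT OPTIMAL).* For both kinds of treatment, there is a $c>0$ such that the following holds for all large $K$. Under some law satisfying the SNMM with time-varying modifiers, a coordinate of the ordinary g-estimator has asymptotic variance at least $e^{cK}$.

In these examples the propensities are known and the outcome regression $E[H_m(\psi_*)\mid X_m]$ is zero. Subtracting that regression, as doubly robust estimators do, does not help.

## 7 Application to off-policy evaluation

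Now let each $A_m$ take finitely many values, and let an outcome $Y_m\in[-1,1]$ be recorded after each treatment and included in the history. The target is the expected value of $\sum_mY_m$ under a given regime $\pi$. We observe complete trajectories, and the probabilities $pr(a\mid X_m)$ are known.

Let $Q_m(X_m,a)$ be the expected value of $\sum_{j\ge m}Y_j$ when $A_m=a$ and $\pi$ is followed afterwards. For known features $Z_m(a)$ with $|Z_m(a)|\le1$, assume
$$Q_m(X_m,a)=\psi_{*m}^\top Z_m(a),\qquad E[Z_m(A_m)Z_m(A_m)^\top]\succeq I/\Gamma,\qquad \pi(a\mid X_m)\le pr(a\mid X_m)/\varepsilon .\tag{3}$$

Wang, Foster and Kakade (2021) show that the first two conditions alone can require exponentially many samples. Jia et al. (2024) prove an exponential lower bound with complete trajectories for general function classes. Amortila et al. (2026) give instance-dependent bounds for one-step linear methods. Under (3), the worst case is sub-exponential.

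**Theorem 7.1** *(OFF-POLICY EVALUATION).* Fix $0<\varepsilon\le1/2$ and $\Gamma>1$. Let $N(\eta)$ be the minimax number of trajectories needed under (3) to estimate the target within $\eta$ with probability at least $3/4$. Uniformly in $0<\eta\le1/6$,
$$\log\{\eta^2N(\eta)\}=\sqrt{2\lambda K\log\Gamma}+O(\log K).$$

## 8 Discussion

Weighting over the whole follow-up and blipping off every later treatment can both lead to exponential variance. For an SNMM, weighting over about $\sqrt K$ times and blipping off the remaining treatments avoids both problems. With time-varying effect modifiers, this attains the optimal exponent.

The results have limitations. They concern the worst case, and a particular study may be much easier. We have not optimized the polynomial factors. The estimators behind the first row of Theorem 6.1 use known propensities and search over a large net, so they are not practical as they stand. We have not determined the leading constant for MSMs with repeated treatment. Finally, the gain over MSMs relies on a correctly specified treatment effect model, and we have not considered censoring.

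## Appendix: Proofs

Constants depend only on $\varepsilon$ and $\Gamma$. Except in A.1 and A.2, $K$ is sufficiently large.

### A.1 Proof of Lemma 5.1

Let $Y_{[j]}=Y^{(\overline A_j,0,\ldots,0)}$, so that $Y_{[K]}=Y$. By Definition 3.1 and Assumption 4.1,
$$E[Y_{[j]}-Y_{[j-1]}\mid X_j,A_j]=A_j\psi_{*j}^\top Z_j.$$
Summing over $j\ge m$ gives $E[H_m(\psi_*)\mid X_m,A_m]=E[Y_{[m-1]}\mid X_m,A_m]$, which does not depend on $A_m$.

For $j>m$, $H_m-H_j$ is a function of $X_j$. Hence $E[H_m(\psi_*)\mid X_j,A_j]$ does not depend on $A_j$, and
$$E[w_jH_m(\psi_*)\mid X_j]=E[H_m(\psi_*)\mid X_j].$$
Remove the factors $w_K,w_{K-1},\ldots$ in turn. ∎

### A.2 Proof of Theorem 6.2

**Lemma A.1.** For every $C>1$, the quantities in (1) satisfy
$$\varepsilon s_m^2/C\le\varepsilon^{-\ell_m}\le s_m^2.$$
If $\lambda\log C\ge1$, then $\sum_{j>m+\ell_m}s_j\le3\sqrt K\,s_m/C$.

*Proof.* Put $r=K-m$ and $y=\sqrt{\log C/\lambda}$. The condition $s_{m+k}\ge s_m/C$ means $\sqrt r-\sqrt{r-k}\le y$. So $\ell_m=r$ if $\sqrt r\le y$, and $\ell_m=\lfloor2y\sqrt r-y^2\rfloor$ otherwise. In both cases
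$$2y\sqrt r-y^2-1\le\ell_m\le2y\sqrt r.$$
Multiply by $\lambda$ and exponentiate.

For the second claim, the first term of the sum is below $s_m/C$, and $s_{j+1}/s_j\le e^{-1/(2\sqrt K)}$. The geometric series is at most $1+2\sqrt K$. ∎

*Step 1: stability of the population equations.* Put $\Phi_m=(A_m-p_m)W_m$ and $b_m(\delta)=E[\Phi_mZ_mD_m(\delta)]$. We show that, for every $\delta$,
$$\|\delta\|\le\Theta_K\max_m|b_m(\delta)|/s_m,\qquad\text{where }\Theta_K=\Gamma K^4s_1.\tag{4}$$

Since $E[W_m\mid X_m,A_m]=1$ and $W_mA_j=0$ within the window,
$$b_m(\delta)=\Sigma_m\delta_m+E\bigl[p_m(1-p_m)Z_m\{u_m(1)-u_m(0)\}\bigr],$$
where $u_m(a)=E[W_mD_{m+\ell_m+1}(\delta)\mid X_m,A_m=a]$.

For initiation, $u_m(1)=0$ and at most one $A_j$ is nonzero, so
$$|u_m(1)-u_m(0)|\le U_m:=\max_{j>m+\ell_m}|\delta_j|.$$
For repeated treatment the same bound holds with $U_m:=2\sum_{j>m+\ell_m}|\delta_j|$. Empty sums and maxima are zero.

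Let $x=(\delta_m^\top\Sigma_m\delta_m)^{1/2}$, so that $|\delta_m|\le x\sqrt{\Gamma/v_m}$. Multiplying the expression for $b_m$ by $\delta_m^\top$ and using Cauchy–Schwarz gives $x^2\le|\delta_m||b_m(\delta)|+x\sqrt{v_m}\,U_m$. Therefore
$$|\delta_m|\le(\Gamma/v_m)|b_m(\delta)|+\sqrt\Gamma\,U_m.\tag{5}$$

Let $y_m=\max_{j\ge m}|\delta_j|/s_j$, with $y_{K+1}=0$. The choice of $C$ gives $\sqrt\Gamma\,U_m\le s_my_{m+1}$. For initiation this follows from (1). For repeated treatment it follows from Lemma A.1, since $\lambda\log C\ge\log2\cdot\log6>1$. Hence
$$y_m\le y_{m+1}+\Gamma K^2\max_j|b_j(\delta)|/s_j.$$
Summing over $m$ and using $\|\delta\|\le Ks_1y_1$ proves (4).

*Step 2: estimated weights.* Let $\hat W_m$ and $\hat\Phi_m$ be computed with the working propensities. Let $P$ be the true law, and let $\tilde P$ be obtained from it by replacing $p_j$ with $\hat p_j$ within the window after $m$. Then $\hat W_m\,d\tilde P=W_m\,dP$, and $\hat W_m\le s_m^2$ by Lemma A.1. In particular $\int\hat W_m^2\,d\tilde P\le s_m^2$.

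The function $\Delta=\sqrt{dP}-\sqrt{d\tilde P}$ satisfies $\int\Delta^2\le\mathrm{KL}(P,\tilde P)\le\rho$. Also $s_m^2\rho\le1$, because $\eta_n\le1$. So
$$E|\hat W_m-W_m|=\int\hat W_m|dP-d\tilde P|\le\int\hat W_m|\Delta|\bigl(2\sqrt{d\tilde P}+|\Delta|\bigr)\le2s_m\sqrt\rho+s_m^2\rho\le3s_m\sqrt\rho .$$
It follows that $E\hat W_m\le4$ and $E\hat\Phi_m^2\le4s_m^2$. Pinsker's inequality gives $E[|\hat p_m-p_m|W_m]\le\sqrt\rho$, so $E|\hat\Phi_m-\Phi_m|\le4s_m\sqrt\rho$.

Put $\zeta=n^{-1/2}+\rho^{1/2}$. For every random vector or matrix $V$ with Frobenius norm at most 1, we obtain
$$E\bigl|P_n(\hat\Phi_mV)-E(\Phi_mV)\bigr|\le4s_m\zeta .$$

*Step 3: the empirical equations.* Take $V=Z_mY$ and $V=Z_mA_jZ_j^\top$ for $j\ge m$. Let $\xi$ be the sum of these errors over all $m$ and $V$, each divided by $s_m$. There are at most $2K^2$ terms. By Markov's inequality, $\xi\le8K^2\zeta/\alpha$ with probability at least $1-\alpha$. On that event $\Theta_K\xi\le1/4$.

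Let $\hat b_m(\delta)=P_n\{\hat\Phi_mZ_mD_m(\delta)\}$. Then $|\hat b_m(\delta)-b_m(\delta)|\le s_m\xi\|\delta\|$, so (4) gives
$$\|\delta\|\le2\Theta_K\max_m|\hat b_m(\delta)|/s_m .$$
The empirical system is therefore nonsingular.

For $\delta=\hat\psi-\psi_*$, we have $\hat b_m(\delta)=P_n\{\hat\Phi_mZ_mH_m(\psi_*)\}$. Its population counterpart is zero by Lemma 5.1, and $|\psi_{*j}|\le2\sqrt\Gamma$. So $|\hat b_m(\delta)|\le2\sqrt\Gamma s_m\xi$, and $\|\delta\|\le4\sqrt\Gamma\Theta_K\xi\le\eta_n$. ∎

### A.3 Upper bounds in Theorem 6.1 with baseline modifiers

**Lemma A.2.** Let $0<\mu\le1$. Suppose that for each $\delta$ with $\|\delta\|=1$ there is a statistic $\Phi_\delta$, computable from one observation and the known propensities, such that under every law in the model
$$E\Phi_\delta^2\le1,\qquad E[\Phi_\delta H(\psi_*)]=0,\qquad E[\Phi_\delta D(\delta)]\ge\mu .$$
Then $N(\eta)\le cK^3\log(5/\mu)/(\mu\eta)^2$ for $\eta\le1$.

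*Proof.* Take a $\mu/2$-net $\mathcal N$ of the unit sphere of $\|\cdot\|$, with at most $(5/\mu)^{Kd}$ points. Since $|D(\delta)|\le\|\delta\|$, every $\delta$ satisfies
$$\max_{\delta'\in\mathcal N}E[\Phi_{\delta'}D(\delta)]\ge\mu\|\delta\|/2.$$

For $\delta'\in\mathcal N$, estimate $E[\Phi_{\delta'}Y]$ and each coordinate of each $E[\Phi_{\delta'}A_mZ_m]$ by the median of means. For a variable with variance at most 1, this estimator has error $O(\sqrt{\log(1/\alpha)/n})$ with probability $1-\alpha$ (Lugosi and Mendelson 2019). So $n=c\,\xi^{-2}K\log(5/\mu)$ observations make all errors at most $\xi$, with probability at least $3/4$.

This yields estimates of $E[\Phi_{\delta'}H(\psi)]$ with error at most $\xi(1+2K\Gamma)$, uniformly over $\|\psi\|\le2K\sqrt\Gamma$. Let $\hat\psi$ minimize the largest absolute estimate over that ball, which contains $\psi_*$. Then
$$\mu\|\hat\psi-\psi_*\|/2\le2\xi(1+2K\Gamma).$$
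Take $\xi=\mu\eta/\{4(1+2K\Gamma)\}$. ∎

Fix $\delta$ with $\|\delta\|=1$. Put $M_m=\max_{j\ge m}|\delta_j^\top Z|$ and $M_{K+1}=0$. For an index $i$ maximizing $|\delta_i|$, Assumption 4.3 gives
$$EM_1\ge E|\delta_i^\top Z|\ge\delta_i^\top\Sigma_i\delta_i/|\delta_i|\ge1/(\Gamma K^3).\tag{6}$$

**MSMs.** Let $W$ and $W'$ be the inverse probability weights for "treat at time $i$ only" and "never treat". Both have conditional mean 1 given $Z$ and are at most $K^2\varepsilon^{-K}$. Take
$$\Phi_\delta=\mathrm{sign}(\delta_i^\top Z)(W-W')\,\varepsilon^{K/2}/(\sqrt2K).$$
The MSM gives $E[(W-W')H(\psi_*)\mid Z]=0$. Also $E[(W-W')D(\delta)\mid Z]=\delta_i^\top Z$. By (6), Lemma A.2 applies with $\mu=\varepsilon^{K/2}K^{-O(1)}$. This gives the upper bound $\lambda K+O(\log K)$ for both kinds of treatment.

**SNMM, initiation.** Take
$$\Phi_\delta=\sum_m\mathrm{sign}(\delta_m^\top Z)\,1_{\{M_m>M_{m+1}\}}(A_m-p_m).$$
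The terms are orthogonal, so $E\Phi_\delta^2\le\sum_mEA_m\le1$. Lemma 5.1 gives $E[\Phi_\delta H(\psi_*)]=0$.

On $T\ge m$, $D(\delta)=\delta_m^\top Z$ if $A_m=1$, and $|D(\delta)|\le M_{m+1}$ if $A_m=0$. Moreover $|\delta_m^\top Z|=M_m$ when $M_m>M_{m+1}$. Therefore
$$E[\Phi_\delta D(\delta)]\ge\sum_mE\bigl[p_m(1-p_m)(M_m-M_{m+1})\bigr]\ge K^{-2}EM_1 .$$
By (6), Lemma A.2 applies with $\mu=1/(\Gamma K^5)$.

**SNMM, repeated treatment.** We construct two regimes with moderate weights, one that raises $D(\delta)$ and one that lowers it.

Condition on $Z$ throughout, and set $\Phi_\delta=0$ if $M_1=0$. Otherwise let $x_j=|\delta_j^\top Z|/M_1$ and $\sigma_j=\mathrm{sign}(\delta_j^\top Z)(2A_j-1)$, with $\mathrm{sign}(0)=1$. Then $\max_jx_j=1$, and $D(\delta)$ equals $(M_1/2)\sum_jx_j\sigma_j$ plus a function of $Z$.

*Step 1: a scale and a starting time.* For $u\ge0$, put $q(u)=\varepsilon e^{u+g(u)}\in[\varepsilon,1)$ and $h(u)=u\{2q(u)-1\}$. Direct calculation, and the bound $1-q(u)\le e^{-2u}/\varepsilon$, give
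$$\mathrm{kl}(q(u),\varepsilon)=h(u)+g(u),\qquad h(u)\ge u-1/\varepsilon.\tag{7}$$

Let $\theta=1+K/\varepsilon$, $b=\sqrt{JK}$ and $g^+=\max(g,0)$. By the definition of $J$,
$$\int_0^b\sum_jg^+(\theta e^tx_j)\,dt\le KJ=\int_0^b2(b-t)\,dt .$$
So there is a smallest $t\in[0,b]$ with $\sum_jg^+(\theta e^tx_j)\le2(b-t)$. Put $u_j=\theta e^tx_j$ for $j=1,\ldots,K$.

By (7), $\sum_jh(u_j)\ge\theta-K/\varepsilon=1$. Let $m$ be the largest index with $\sum_{j\ge m}h(u_j)\ge1$. Then $\sum_{j>m}h(u_j)<1$, so (7) gives
$$\sum_{j>m}u_j\le\theta,\qquad \kappa:=\sum_{j>m}\mathrm{kl}(q(u_j),\varepsilon)\le1+2(b-t).\tag{8}$$

*Step 2: the regimes.* Let $\tilde p_j=pr(\sigma_j=1\mid X_j)\in[\varepsilon,1-\varepsilon]$. The first regime follows the observed treatment process before time $m$. At times $j\ge m$, it sets $\sigma_j=1$ with probability $\max\{q(u_j),\tilde p_j\}$. Let $w_j\in[0,1/\varepsilon]$ be its likelihood ratio at time $j$.

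Put $R=2(b-t)+K^{1/3}$. As soon as $w_{m+1}\cdots w_j>e^R$, the regime *stops*: it returns to the observed treatment process, and all later weights are 1. The total weight $W^+=\prod_jw_j$ therefore has mean 1 and is at most $e^R/\varepsilon^2$. Write $E^+$ and $pr^+$ for expectation and probability under this regime.

For $0<\nu\le1$ and $0\le w\le1/\varepsilon$,
$$w^{1+\nu}\le w+\nu w\log w+c\nu^2(w\log w-w+1).$$
This follows by expanding $e^{\nu\log w}$ to second order, since $w\log^2w$ is at most a constant times $w\log w-w+1$ on this interval.

Because $\tilde p_j\ge\varepsilon$, we have $E[w_j\log w_j\mid X_j]\le\mathrm{kl}(q(u_j),\varepsilon)$. Hence
$$E^+[w_j^\nu\mid X_j]=E[w_j^{1+\nu}\mid X_j]\le\exp\{\nu(1+c\nu)\,\mathrm{kl}(q(u_j),\varepsilon)\}.$$
Iterate this over $j>m$, and take $\nu=K^{-1/4}$. Markov's inequality and (8) give
$$pr^+(\text{stop})\le\exp\{\nu(\kappa+c\nu\kappa-R)\}=O\bigl(e^{-K^{1/12}}\bigr).$$

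Until the regime stops, $E^+[\sigma_j\mid X_j]\ge2q(u_j)-1$, and it has not stopped at time $m$. So, by (8),
$$E^+\sum_{j\ge m}u_j\sigma_j\ge\sum_{j\ge m}h(u_j)-2\theta\,pr^+(\text{stop})\ge\tfrac12 .$$
Define $W^-$ in the same way with $-\sigma_j$ in place of $\sigma_j$. The two regimes agree before time $m$, so
$$E\Bigl[(W^+-W^-)\sum_{j=1}^Ku_j\sigma_j\Bigm| Z\Bigr]\ge1.$$

*Step 3: the instrument.* Let $\Phi_\delta=\varepsilon e^{-R/2}(W^+-W^-)/\sqrt2$. Then $E[\Phi_\delta^2\mid Z]\le1$, and Lemma 5.1 gives $E[\Phi_\delta H(\psi_*)\mid Z]=0$. Finally,
$$E[\Phi_\delta D(\delta)\mid Z]\ge\frac{\varepsilon e^{-R/2}M_1}{2\sqrt2\,\theta e^t}=\frac{\varepsilon M_1}{2\sqrt2\,\theta}\exp\bigl(-\sqrt{JK}-K^{1/3}/2\bigr).$$
By (6) and Lemma A.2, $\log\{\eta^2N(\eta)\}\le2\sqrt{JK}+O(K^{1/3})$. ∎

### A.4 Lower bounds in Theorem 6.1

We use Le Cam's two-point method (Tsybakov 2009). Each example specifies the covariate process, the randomization probabilities $p_m$, and a function $f(\overline L_K,\overline A_K)$.

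Under $P_t$, the outcome is $\pm1$ with conditional mean $tf$. Generate all counterfactual outcomes from one independent uniform variable, so that Assumption 4.1 holds. In each example $d=1$, the model holds with $\psi_*=t\delta$, and $\sup|f|\le2\|\delta\|$.

Take $t=3\eta/\|\delta\|$, so that $|tf|\le1$. Then $\mathrm{KL}(P_t,P_0)\le t^2Ef^2$. An estimator that is within $\eta$ with probability $3/4$ under both laws forces the total variation distance between the samples to be at least $1/2$. By Pinsker's inequality,
$$\eta^2N(\eta)\ge\frac{\|\delta\|^2}{18\,Ef^2}.\tag{9}$$

**A design for initiation.** Let $S$ be a baseline covariate, uniform on $\{1,\ldots,K\}$. On $T\ge m$, let $p_m=K^{-2}$ if $m<S$, and $p_m=1-\varepsilon$ if $m\ge S$. Then
$$E[p_m(1-p_m);S=m]\ge\frac{\varepsilon}{4K},\qquad E[p_m(1-p_m);S>m]\le K^{-2}.\tag{10}$$
In particular $v_m\ge K^{-2}$.

**Initiation, SNMM with baseline modifiers.** Take $Z=1$ and $f=A_1$. Then (9) gives $\eta^2N(\eta)\ge1/18$.

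**Initiation, SNMM with time-varying modifiers.** Use (1) with $C^2=\Gamma\{1-4/(\varepsilon K)\}$, and set $s_{K+1}=0$. Define
$$Z_m=\min\{1,s_S/(Cs_m)\},\qquad f=\min(s_S,Cs_T)-s_S .$$
If $S\le m$, then $Z_m\ge1/C$. So (10) gives $\Sigma_m/v_m\ge C^{-2}\{1-4/(\varepsilon K)\}=1/\Gamma$.

Starting at time $m$ rather than never changes $f$ by $Cs_mZ_m$. The SNMM thus holds with $\delta_m=Cs_m$, and $|f|\le s_1$.

Now $f=0$ unless $T>S+\ell_S$. Given $S$, this event has probability at most $\varepsilon^{\ell_S+1}$. By Lemma A.1,
$$Ef^2\le\max_ms_m^2\varepsilon^{\ell_m+1}\le C.$$
Hence (9) gives $\log\{\eta^2N(\eta)\}\ge\log s_1^2-O(1)=\sqrt{2\lambda K\log\Gamma}-O(1)$.

**Initiation, MSM.** Take $Z=1$ and $f=1_{\{S=1,\,T=K+1\}}$. The MSM holds with $\delta_m=-1/K$, and $Ef^2=\varepsilon^K/K$. This gives the lower bound $\lambda K$ for large $K$.

**Repeated treatment, SNMM with time-varying modifiers.** Use (1) with $C=\sqrt K/\log K$. Let the $A_m$ be independent Bernoulli$(1-\varepsilon)$ variables. Put $F_0=0$ and
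$$F_m=F_{m-1}+A_ms_mZ_m,$$
where $Z_m=-1$ if $F_{m-1}>0$ and $Z_m=1$ otherwise. With $f=F_K$, the SNMM holds with $\delta_m=s_m$, and $\Sigma_m=v_m$.

If $|F_{m-1}|\le s_m$, then $|F_m|\le s_m$. Otherwise $|F_m|=|F_{m-1}|-A_ms_m$. Let $\tau$ be the last $m$ with $|F_{m-1}|\le s_m$; the time $m=1$ always qualifies. Then
$$0\le|f|\le s_\tau-\sum_{j>\tau}A_js_j .$$
So $|f|\le s_\tau$, and at most $C$ times in the window after $\tau$ are treated.

For a Binomial$(\ell,1-\varepsilon)$ variable $B$ with $\ell\le K$, Markov's inequality for $(\varepsilon/K)^B$ gives $pr(B\le C)\le e\,(K/\varepsilon)^C\varepsilon^\ell$. Summing over the possible values of $\tau$ and using Lemma A.1,
$$Ef^2\le\sum_ms_m^2\,e\,(K/\varepsilon)^C\varepsilon^{\ell_m}\le eK(C/\varepsilon)(K/\varepsilon)^C=e^{O(\sqrt K)} .$$
Since $\log s_1^2=\sqrt{2\lambda K\log K}-o(\sqrt K)$, (9) gives the claim.

**Repeated treatment, SNMM with baseline modifiers.** Take $Z=1$. In this example only, let $s_m=\exp\sqrt{J(K-m)}$. Put
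$$F_m=\sum_{j\le m}s_j(2A_j-1),\qquad f=F_K,$$
so that the SNMM holds with $\delta_m=2s_m$. Let $p_m=\varepsilon$ if $F_{m-1}>0$, and $p_m=1-\varepsilon$ otherwise. This is a weighted version of the biased coin design of Efron (1971).

Let $e_m=2A_m-1$ if $F_{m-1}>0$, and $e_m=1-2A_m$ otherwise. The $e_m$ are independent signs with $pr(e_m=1)=\varepsilon$. If $|F_{m-1}|\le s_m$, then $|F_m|\le2s_m$. Otherwise $|F_m|=|F_{m-1}|+s_me_m$. Considering the last time the first case occurs gives
$$f^2\le\sum_m\Bigl(2s_m+\sum_{j>m}s_je_j\Bigr)_+^2 .$$

Use $x_+^2\le(s_m/u_0)^2e^{u_0x/s_m}$. With $r=K-m$, the expectation of term $m$ is at most $u_0^{-2}\exp(2u_0+2\sqrt{Jr}-G_r)$, where
$$G_r=\sum_{k=1}^rg\Bigl(u_0e^{-\sqrt J(\sqrt r-\sqrt{r-k})}\Bigr).$$
The summands are nonnegative. Putting $k=\lceil y\sqrt r\rceil$, Fatou's lemma gives
$$\liminf_{r\to\infty}\frac{G_r}{\sqrt r}\ge\int_0^\infty g\bigl(u_0e^{-\sqrt Jy/2}\bigr)\,dy=2\sqrt J .$$
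Thus $Ef^2\le e^{o(\sqrt K)}$. Since $\|\delta\|\ge s_1$, (9) gives the lower bound $2\sqrt{JK}-o(\sqrt K)$.

**Repeated treatment, MSM.** Take $Z=1$. Let the $L_m$ otherwise consist of independent fair bits, and let $A_m$ equal the $m$th bit with probability $1-\varepsilon$. Let $M$ count the times at which they differ, and put $f=A_11_{\{M\ge K/2\}}$.

Under every fixed treatment sequence, $M$ is Binomial$(K,1/2)$. So the MSM holds with $\delta_1\ge1/2$ and all other $\delta_m=0$. In the observed data, $M$ is Binomial$(K,\varepsilon)$, and Chernoff's bound gives $Ef^2\le\{4\varepsilon(1-\varepsilon)\}^{K/2}$. Apply (9).

Together with A.2 and A.3, this proves Theorem 6.1. ∎

### A.5 Proof of Theorem 6.3

Take $d=1$, and let $Y$ be an independent fair sign, so that $\psi_*=0$. Let $B$ be the upper triangular matrix with entries $B_{mj}=E[Z_m(A_m-p_m)A_jZ_j]$ for $j\ge m$. The estimating functions at $\psi_*$ are uncorrelated, with variances $B_{mm}\le1$.

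Let $\delta$ solve $B\delta=(B_{11},\ldots,B_{KK})^\top$. By Cauchy–Schwarz, the asymptotic variance of $\hat\psi_m$ is
$$\sum_j(B^{-1})_{mj}^2B_{jj}\ge\delta_m^2/K.$$

Suppose that $B_{mj}\le0$ for all $j>m$. Suppose also that, for some fixed $k$ and $\kappa>1$,
$$-\sum_{j=m+1}^{m+k}B_{mj}\ge\kappa B_{mm}\qquad\text{for }3\le m\le K-k.\tag{11}$$
Since $\delta_m=1-\sum_{j>m}B_{mj}\delta_j/B_{mm}$, backward induction gives $\delta_3\ge\kappa^{\lfloor(K-3)/k\rfloor}$. It remains to give examples with these properties.

*Initiation.* Use the design in A.4. With $z=\Gamma^{-1/2}$, let $Z_m=z$ for $m\le S$ and $Z_m=1$ for $m>S$. Assumption 4.3 holds, and $B_{mj}=-E[Z_mp_mA_jZ_j]\le0$ for $j>m$. Put
$$\omega=E[p_m(1-p_m);S=m]\in\Bigl[\frac{\varepsilon}{4K},\frac1K\Bigr],\qquad\omega'=E[p_m(1-p_m);S<m]\le\frac1K.$$
Then $B_{mm}\le z^2\omega+\omega'+K^{-2}$, while the left side of (11) is at least $(1-\varepsilon^k)(z\omega+\omega')$. Since $z<1$, (11) holds for a sufficiently large fixed $k$ and all large $K$.

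*Repeated treatment.* Let $p_m=1/2$ and $e_m=Z_m(2A_m-1)$. Let $Z_m=1$ for $m\le3$. For $m\ge4$, let $Z_m$ be minus the majority of $e_{m-1},e_{m-2},e_{m-3}$. The $e_m$ are independent fair signs, and $B_{mm}=1/4$.

For $j>m$, $B_{mj}=E[e_mZ_j]/4$. This equals $-1/8$ if $4\le j\le m+3$, and zero otherwise. So (11) holds with $k=3$ and $\kappa=3/2$. ∎

### A.6 Proof of Theorem 7.1

Use (1) with $C=\sqrt\Gamma$, and set $s_{K+1}=0$.

*Upper bound.* Define
$$W_{m,j}=\prod_{i=m+1}^j\frac{\pi(A_i\mid X_i)}{pr(A_i\mid X_i)},\qquad \tilde Z_m=\sum_a\pi(a\mid X_m)Z_m(a),\qquad m'=m+\ell_m+1.$$
With $\tilde Z_{K+1}=0$ and $\psi_{K+1}=0$, solve
$$P_n\Bigl[Z_m(A_m)\Bigl\{\sum_{j=m}^{m'-1}W_{m,j}Y_j+W_{m,m'-1}\psi_{m'}^\top\tilde Z_{m'}-\psi_m^\top Z_m(A_m)\Bigr\}\Bigr]=0,\qquad m=1,\ldots,K.$$
These equations are unbiased by (3) and the definition of $Q_m$. Up to sign, their linear part has expectation
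$$b_m(\delta)=E\bigl[Z_m(A_m)\{\delta_m^\top Z_m(A_m)-W_{m,m'-1}\delta_{m'}^\top\tilde Z_{m'}\}\bigr].$$
The argument for (5) gives $|\delta_m|\le\Gamma|b_m(\delta)|+\sqrt\Gamma|\delta_{m'}|$. Since $\sqrt\Gamma s_{m'}\le s_m$, (4) holds.

Equation $m$ involves at most $K+2$ sample averages of vectors or matrices. Each averaged variable has second moment at most $s_m^2$, by Lemma A.1. Also $|\psi_{*m}|\le K\sqrt\Gamma$. Step 3 of A.2 therefore gives $\|\hat\psi-\psi_*\|\le K^{O(1)}s_1/\sqrt n$ with probability at least $7/8$, whenever this bound is at most 1.

The target is $\psi_{*1}^\top E\tilde Z_1$. Estimate it by $\hat\psi_1^\top P_n\tilde Z_1$. By Chebyshev's inequality, the additional error is $O(K/\sqrt n)$ with probability at least $7/8$. Thus $\eta^2N(\eta)\le K^{O(1)}s_1^2$.

*Lower bound.* Let the $A_m$ be independent Bernoulli$(1-\varepsilon)$ variables, and let $\pi$ never treat. Let $S_m$ be the latest treated time up to and including $m$, with $S_m=1$ if there is none. Put
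$$Z_m(A_m)=\min\{1,s_{S_m}/(Cs_m)\}\in[1/C,1],\qquad f_m=\min(s_{S_m},Cs_m)-\min(s_{S_m},Cs_{m+1})\ge0 .$$
Under $P_t$, the $Y_m$ are conditionally independent signs with means $tf_m$.

When $\pi$ is followed after time $m$, $S_j$ stays equal to $S_m$, and $\sum_{j\ge m}f_j$ telescopes to $Cs_mZ_m(A_m)$. So (3) holds, and the target equals $ts_1$.

For each $i$, the sum of $f_m$ over the times with $S_m=i$ is at most $s_i$. It is zero unless the whole window after $i$ is untreated. By Lemma A.1,
$$\mathrm{KL}(P_t,P_0)\le t^2E\sum_mf_m^2\le t^2\sum_is_i^2\varepsilon^{\ell_i}\le t^2KC/\varepsilon .$$
Taking $t=3\eta/s_1$ and arguing as for (9) gives $\eta^2N(\eta)\ge\varepsilon s_1^2/(18KC)$. Finally, $\log s_1^2=\sqrt{2\lambda K\log\Gamma}+o(1)$. ∎
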